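\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\h}{\mathcal H}
\newcommand{\ms}{\mathcal S}
\newcommand{\mt}{\mathcal T}
\newcommand{\me}{\mathcal E}
\newcommand{\mg}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}\ }

\title{Plateau's laws imply local minimality.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a partition of a region in $\R^n$ whose interfaces have constant mean curvature and meet in equilibrium along $C^{1,\alpha}$ junctions modeled on simplex cones. We prove that it minimizes weighted perimeter, under a volume constraint, in a small ball about each point. In $\R^3$ this confirms a conjecture of Morgan and gives the converse of Taylor's theorem on soap films, tetrahedral points included. We also prove that a strictly stable cluster or periodic foam of this kind is an isolated $L^1$ local minimizer, up to rigid motions.
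\end{abstract}

\maketitle

\section{Introduction.}

We show that a partition obeying Plateau's laws has the least weighted perimeter for its volumes in a small ball about each of its points. If in addition its second variation is positive, we show that it is an isolated local minimizer in the $L^1$ topology. Both results hold in every dimension and for simplex junctions of every order. They come from adapting to curved interfaces the argument that Adimurthi and Sternberg \cite{AS} gave for the flat tetrahedral cone.

For a partition $\mt=(T_1,\dots,T_N)$ by sets of finite perimeter, the energy in question is
\[
E(\mt;U):=\sum_{i<j}c_{ij}\,\h^{n-1}(\pa^*T_i\cap\pa^*T_j\cap U).
\]
We assume throughout that
\begin{equation}\label{weights}
c_{ij}=|P_i-P_j|\quad\text{for affinely independent points }P_1,\dots,P_N\in\R^{N-1}.
\end{equation}
This includes equal weights, which is the case of soap films and soap bubbles. For $N=4$ it is the positive definiteness condition of \cite{AS}.

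Taylor \cite{Taylor} proved that a locally area-minimizing surface in $\R^3$ looks, up to a $C^{1,\alpha}$ diffeomorphism, like a plane, like three half-planes meeting at $120^\circ$, or like the cone over the edges of a regular tetrahedron. The converse asks whether an equilibrium surface with this structure minimizes area in small balls. For one sheet this is classical. Lawlor and Morgan proved it for flat simplex cones \cite{LM1} and for three curved minimal surfaces meeting along a junction \cite{LM2}.

For sheets of constant mean curvature, Morgan \cite[Theorem 2.1]{Morgan} treated $C^1$ deformations near a triple junction. He conjectured \cite[Conjecture 2.4]{Morgan} that every stationary regular partition with strictly minimizing tangent cones is locally minimizing under a volume constraint. We follow the account of this conjecture given by Milman and Xu \cite[\S1.1]{MX}. We know of no earlier result for a general curved tetrahedral point. One obstacle is that the sheets are only known to be $C^{1,\alpha}$ at such a point, and Colombo, Edelen and Spolaor \cite{CES} suspect that this is sharp.

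A second question is whether positive second variation implies local minimality of the whole configuration. For smooth hypersurfaces this is known from the work of White \cite{White}, Morgan and Ros \cite{MR}, and Acerbi, Fusco and Morini \cite{AFM}. For clusters in dimensions two and three, the convergence theorems of \cite{CLM,LeM} reduce questions of this type to $C^1$-small deformations. Flat planar networks are treated in \cite{FHLS2}, and the flat tetrahedral cone in a suitable container in \cite{AS}. Recent preprints \cite{Wang,Sullivan} prove global minimality of the standard bubbles, which form one explicit family.

Our main results, Theorems \ref{small} and \ref{stable}, answer both questions for partitions whose junctions are modeled on simplex cones. For equal weights in $\R^2$ and $\R^3$ there are no other minimizing cones, so Morgan's conjecture is settled in these dimensions. In higher dimensions we prove it at every simplex junction. We make no claim at other singularities, such as Brakke's cone over the hypercube \cite{Brakke}. Combined with Taylor's theorem, Theorem \ref{small} characterizes soap films.

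\begin{Theorem}\label{films}
Let $U\subset\R^3$ be open. Let $\Sigma\subset U$ be a relatively closed set of locally finite area that equals the support of the restriction of $\h^2$ to $\Sigma$. The following are equivalent.
\begin{enumerate}[(i)]
\item Each point of $\Sigma$ is the center of a ball $B$ such that $\h^2(\Sigma\cap B)\le\h^2(\phi(\Sigma\cap B))$ for every Lipschitz map $\phi:B\to B$ equal to the identity outside a compact subset of $B$.
\item Near each of its points, $\Sigma$ is carried by a $C^{1,\alpha}$ diffeomorphism onto one of Taylor's three cones. Its sheets are minimal surfaces, and they meet in threes at $120^\circ$.
\end{enumerate}
\end{Theorem}

The proof in \cite{AS} has two steps. The phases of a competitor are first corralled near their expected positions. The Gauss--Green theorem is then applied to constant vectors forming a simplex with edge lengths $c_{ij}$, which is the paired calibration of \cite{LM1}. Here we let this simplex turn from point to point. That produces an error, namely an integral over the region where the competitor has the wrong phase, with a weight that is singular at the quadruple points. The corralling step becomes a weighted estimate, Lemma \ref{corral}, bounding this error by the amount by which the competitor fails to be calibrated. No regularity theory for competitors is needed.

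Approximate calibrations with quadratically shortened vectors were developed for triple junctions in \cite{FHLS1,HL}, and calibrations are used for quantitative estimates in \cite{DPM}. The limiting argument in the proof of Theorem \ref{stable} is a variant of De Giorgi's blow-up.

\medskip
\noindent\underline{Organization of the paper:} Section \ref{prelim} fixes notation and describes the equilibria and their second variation. Section \ref{main} states the main results and proves them, given a local calibration. That calibration is built in Section \ref{construct}.

\section{Preliminaries.}\label{prelim}

\subsection{Partitions with sets of finite perimeter.}
Let $n\ge2$, and let $M$ be an open subset of $\R^n$ or a flat torus. A partition $\mt$ of $M$ consists of $N$ sets of locally finite perimeter which are disjoint and cover $M$, up to null sets. We write $T_{ij}:=\pa^*T_i\cap\pa^*T_j$, and $\nu^T_{ij}$ for the unit normal pointing from $T_i$ to $T_j$. We set $|\mt\Delta\ms|:=\sum_i|T_i\Delta S_i|$. For background see \cite{AFP,Maggi}.

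Given functions or vector fields $\xi_1,\dots,\xi_N$, we write $\xi_{ij}:=\xi_j-\xi_i$. For compactly supported continuous vector fields in $W^{1,1}$, mollification and the Gauss--Green theorem give
\begin{equation}\label{GG}
\sum_i\int_{T_i}\dv\xi_i=-\sum_{i<j}\int_{T_{ij}}\xi_{ij}\cdot\nu^T_{ij}.
\end{equation}
Constants $C$ may depend on the fixed partition $\ms$ below and on the region considered, but never on a competitor. We write $a\approx b$ for $C^{-1}a\le b\le Ca$.

\subsection{Description of the equilibria.}
Let $I\subset\{1,\dots,N\}$ have at most $n+1$ elements. Let $(A_i)_{i\in I}$ be a congruent copy in $\R^n$ of the simplex $(P_i)_{i\in I}$, with barycenter $0$. For $j\in I$ put
\[
D_j(y):=\max_{l\in I}\,(A_l-A_j)\cdot y,\qquad K_j:=\{D_j=0\}.
\]
The sets $K_j$ form the \emph{simplex cone} $\mathcal K^I$. The phases outside $I$ are absent from it.

In the span of the $A_i$ there are unique vectors $a_l$, $l\in I$, with
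\begin{equation}\label{dual}
a_l\cdot(A_j-A_i)=\delta_{lj}-\delta_{li}.
\end{equation}
If we start in $K_k$ and move with velocity $a_j$, $j\ne k$, then $D_j$ decreases at unit rate and the other $D_l$ stay constant until $K_j\cap K_k$ is reached. Hence for $J\subset I$,
\begin{equation}\label{rhoJ}
\rho_J(y):=\sum_{l\in J}D_l(y)\approx\dist\Big(y,\bigcap_{l\in J}K_l\Big).
\end{equation}

\begin{Definition}\label{plateau}
A partition $\ms=(S_1,\dots,S_N)$ of $M$ by closed sets is a \emph{Plateau partition} if, for some $\alpha\in(0,1)$ and some constants $p_1,\dots,p_N$, the following hold.
\begin{enumerate}[(P1)]
\item Near each point $x_0$, a $C^{1,\alpha}$ diffeomorphism sending $x_0$ to $0$ carries $\ms$ to a simplex cone.
\item Let $\nu_{ij}$ be the unit normal to the face $\Sigma_{ij}:=S_i\cap S_j$ pointing into $S_j$. The mean curvature $H_{ij}=\dv_\Sigma\nu_{ij}$ satisfies $c_{ij}H_{ij}=p_i-p_j$ weakly in the interior of the face, and
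\[
c_{ij}\nu_{ij}+c_{jk}\nu_{jk}+c_{ki}\nu_{ki}=0\quad\text{on }S_i\cap S_j\cap S_k .
\]
\end{enumerate}
\end{Definition}

We denote by $\Sigma$, $\Gamma$ and $Z$ the sets of points lying in at least two, three and four cells respectively. We put
\[
d_j:=\min\{1,\dist(\cdot,S_j)\},\qquad \rho:=\min\{1,\dist(\cdot,Z)\},\qquad
w_j:=\rho^{\alpha-2}\min\{d_j,\rho\},
\]
so that $w_j\ge d_j$. The distance from a competitor to $\ms$ will be measured by
\[
\beta(\mt):=\sum_j\int_{T_j}d_j .
\]
On a bounded region, $|T_j\setminus S_j|\le Cs+\beta(\mt)/s$ for $0<s\le1$. The same holds on all of $M$ if $\Sigma$ is compact. So when $\beta(\mt)\le1$,
\begin{equation}\label{L1}
|\mt\Delta\ms|^2\le C\beta(\mt).
\end{equation}

\subsection{The second variation.}
It will follow from Proposition \ref{calib} that the faces are smooth up to $\Gamma\setminus Z$, and that $\II_{ij}:=\nabla_\Sigma\nu_{ij}$ satisfies $|\II_{ij}|\le C\rho^{\alpha-1}$.

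At a point of $\Gamma\setminus Z$, let $a$ run over the pairs $ij,jk,ki$ that meet there, and let $\eta_a$ be the outer conormal of $\Sigma_a$. There is a quarter turn $\mathsf J$ of the normal plane $\Pi$ of $\Gamma$ with $\eta_a=\mathsf J\nu_a$ for all three pairs. Since $\II_a(\eta_a,\eta_a)=H_a-\dv_\Gamma\nu_a$, condition (P2) gives
\[
\sum_a c_a\II_a(\eta_a,\eta_a)=0,\qquad\sum_a c_a\eta_a=0 .
\]
Hence there is a unique linear form $\vartheta$ on $\Pi$ with
\begin{equation}\label{theta}
\vartheta(\eta_a)=\II_a(\eta_a,\eta_a)\quad\text{for all three }a.
\end{equation}
We set $q_a:=\vartheta(\nu_a)$.

Suppose that $\Sigma$ is compact. Let $\mathbf H$ be the space of families $f_{ij}=-f_{ji}\in H^1(\Sigma_{ij})$ whose traces satisfy $\sum_ac_af_a=0$ on $\Gamma\setminus Z$. On $\mathbf H$ define
\[
Q(f):=\sum_{i<j}c_{ij}\Big(\int_{\Sigma_{ij}}|\nabla f_{ij}|^2-|\II_{ij}|^2f_{ij}^2+\int_{\Sigma_{ij}\cap\Gamma}q_{ij}f_{ij}^2\Big).
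\]
The integrals converge by Hardy's inequality and the trace inequality, because $Z$ has codimension at least two in each face. For equal weights $Q$ is the usual index form; see \cite{HMRR} and \cite[\S1.2]{MX}.

We call $\ms$ \emph{strictly stable} if $Q(f)>0$ for every $f\in\mathbf H$ that satisfies $\sum_j\int_{\Sigma_{ij}}f_{ij}=0$ for all $i$ and is not the normal component of a Killing field of $M$.

\section{The main results.}\label{main}

Throughout this section $\ms$ is a Plateau partition of $M$.

\begin{Theorem}\label{small}
Each $x_0\in M$ has a radius $r>0$ and a constant $c>0$ with the following property. Every partition $\mt$ that agrees with $\ms$ outside $B(x_0,r)$ satisfies
\[
E(\mt;B(x_0,2r))-E(\ms;B(x_0,2r))-\sum_ip_i\int(\chi_{T_i}-\chi_{S_i})\ \ge\ c\,|\mt\Delta\ms|^2 .
\]
In particular, $\ms$ is the unique minimizer among such partitions with the same volumes. If all the $p_i$ are equal, no volume constraint is needed.
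\end{Theorem}

\begin{Theorem}\label{stable}
Let $M$ be a flat torus, or let $M=\R^n$ and let all cells but one be bounded. Put $\operatorname{d}(\mt,\ms):=\inf_R|R\mt\Delta\ms|$, where $R$ ranges over the identity component of the isometry group of $M$. If $\ms$ is strictly stable, there are $\delta,c>0$ such that
\[
E(\mt;M)\ge E(\ms;M)+c\operatorname{d}(\mt,\ms)^2
\]
whenever $\mt$ has the same volumes as $\ms$ and $\operatorname{d}(\mt,\ms)\le\delta$.
\end{Theorem}

Both proofs use the following calibration, which is constructed in Section \ref{construct}.

\begin{Proposition}\label{calib}
Let $x_0\in M$ and $I:=\{i:x_0\in S_i\}$. On some ball $B_0$ about $x_0$ there is a $C^1$ diffeomorphism $\Psi$, smooth off $Z$, with $\Psi(x_0)=0$, which carries $\ms$ to $\mathcal K^I$. Regard $D_j$ and $\rho_J$ as functions on $B_0$ through $\Psi$, and for $i,j\in I$ put
\[
\ell_i:=A_i\cdot\Psi,\qquad m_{ij}:=\frac{\nabla\ell_{ij}}{|\nabla\ell_{ij}|},\qquad
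\omega_j:=D_j^2+\sum_{J\subset I,\ |J|=4}D_j^2(D_j+\rho_J)^{\alpha-2}.
\]
There are continuous vector fields $\xi_1,\dots,\xi_N$ on $B_0$, of class $C^2$ on each $S_k\setminus Z$, such that:
\begin{enumerate}[(I)]
\item $|\nabla\xi_i|\le C\rho^{\alpha-1}$ and $|\nabla^2\xi_i|\le C\rho^{\alpha-2}$ on each $S_k\setminus Z$.
\item $\xi_{ij}=c_{ij}\nu_{ij}$ on $\Sigma_{ij}$. On $\Sigma_{ij}\setminus Z$ one has $\nu_{ij}\cdot\pa_V\xi_{ij}=0$ for all $V\in\R^n$, the derivative being that of the restriction to any cell containing the point.
\item For every unit vector $\nu$ and all $i\ne j$,
\[
C\,(c_{ij}-\xi_{ij}\cdot\nu)\ge
\begin{cases}|\nu-m_{ij}|^2+\omega_i+\omega_j&\text{if }i,j\in I,\\ 1&\text{otherwise.}\end{cases}
\]
\end{enumerate}
\end{Proposition}

The fields are in $W^{1,1}$ by (I), since $Z$ has codimension at least three. For a competitor $\mt$, let $e$ be the measure with density $c_{ij}-\xi_{ij}\cdot\nu^T_{ij}\ge0$ on $T_{ij}$, $i<j$. Let $\me(\mt)$ be its total mass, and put
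\[
g_{kj}:=\dv\xi_{kj}+p_j-p_k,\qquad \mg(\mt):=\sum_{j\ne k}\int_{T_j\cap S_k}g_{kj}.
\]
Suppose that $\mt$ differs from $\ms$ only in a compact subset of $B_0$. Applying \eqref{GG} to both partitions and subtracting, we obtain
\begin{equation}\label{identity}
E(\mt)-E(\ms)-\sum_ip_i\int(\chi_{T_i}-\chi_{S_i})=\me(\mt)-\mg(\mt).
\end{equation}

Properties (I) and (II) alone imply, after shrinking $B_0$, that
\begin{equation}\label{gbound}
|g_{kj}|\le Cw_j\quad\text{in }S_k .
\end{equation}
Indeed, $|g_{kj}|\le C\rho^{\alpha-1}$ everywhere, which suffices unless $d_j$ is a small fraction of $\rho$. In that case a path of length at most $Cd_j$ in $S_k$ joins the point to $\Sigma_{kj}$, and $|\nabla g_{kj}|\le C\rho^{\alpha-2}$ along it. On $\Sigma_{kj}$, (II) gives $\dv\xi_{kj}=c_{kj}H_{kj}$, so $g_{kj}=0$ there.

We next bound the region where a competitor has the wrong phase. Put $\gamma:=\alpha/2$, and set $D_j:=1$ for $j\notin I$, so that $D_j\approx d_j$ for all $j$. For $J\subset I$ with $|J|\in\{3,4\}$ define
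\[
\psi_{j,J}:=\rho_J^{\,\gamma+3-|J|}\,\frac{D_j}{D_j+\rho_J}.
\]
If $|I|\ge4$, choosing $J$ with $\rho_J\approx\rho$ shows that
\begin{equation}\label{wpsi}
w_j\le C\rho^\gamma\sum_{|J|=4}\psi_{j,J}.
\end{equation}
If $|I|\le3$, then $w_j\le Cd_j$ on $B_0$.

\begin{Lemma}\label{corral}
For every partition $\mt$ and every Lipschitz function $\varphi$ with compact support in $B_0$,
\begin{equation}\label{hardy}
\int_{T_j}\varphi^2\psi_{j,J}\le C\int\varphi^2\,de+C\int_{T_j}|\nabla\varphi|^2d_j .
\end{equation}
If $\mt$ agrees with $\ms$ outside $B(x_0,r)\Subset B_0$, then also
\begin{equation}\label{poinc}
\beta(\mt)\le Cr\,\me(\mt).
\end{equation}
\end{Lemma}

\begin{proof}
We work in the coordinates $y=\Psi(x)$. This changes volumes and areas by bounded factors. It turns $m_{ji}$ into the constant normal $n_{ji}:=(A_i-A_j)/c_{ij}$, and it changes $|\nu-m_{ji}|$ by a bounded factor.

Write $\psi:=\psi_{j,J}$, and consider the Lipschitz field
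\[
v:=-\sum_{l\in J\setminus\{j\}}D_l\,a_l,\qquad |v|\le C\rho_J .
\]
In $K_k$ we have $D_l=(A_k-A_l)\cdot y$ for $l\in I$. So for $k\neq j$, \eqref{dual} gives
\[
\dv v=|J\setminus\{j,k\}|\ge|J|-2,\qquad v\cdot\nabla D_j=0,\qquad 0\le v\cdot\nabla\rho_J\le\rho_J .
\]
As a function of $\rho_J$ with $D_j$ fixed, $\psi$ satisfies $\rho_J\,\pa\psi/\pa\rho_J\ge(\gamma+2-|J|)\psi$. Since $\psi=0$ on $K_j$, it follows that
\begin{equation}\label{divpos}
\dv(\psi v)\ge\gamma\psi\quad\text{a.e.}
\end{equation}
The field $\psi v$ is continuous and in $W^{1,1}$. It satisfies $\psi|v|^2\le CD_j$, and $\psi|v|\le C\sqrt{\omega_j}$ if $j\in I$.

If $i,j\in I$, then \eqref{dual} gives $v\cdot n_{ji}\le0$. On $T_{ij}$ we therefore have
\[
\psi v\cdot\nu^T_{ji}\le C\sqrt{\omega_j}\,|\nu^T_{ji}-n_{ji}|,
\]
which by (III) is at most $C$ times the density of $e$. The same bound holds when $i$ or $j$ is not in $I$, because $\psi v$ is bounded and the density is bounded below. The Gauss--Green theorem for $\varphi^2\psi v$ on $T_j$ now yields
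\[
\gamma\int_{T_j}\varphi^2\psi\le C\int\varphi^2\,de+2\int_{T_j}|\varphi||\nabla\varphi|\,\psi|v| .
\]
The last integrand, with its factor $2$, is at most $\frac\gamma2\varphi^2\psi+C|\nabla\varphi|^2D_j$. This proves \eqref{hardy}.

For \eqref{poinc} we repeat the argument with $\psi:=D_j$. If $j\in I$, take $v:=y+D_ja_j$. Then $c_{ij}\,v\cdot n_{ji}=-D_i\le0$, and outside $K_j$ we have $v\cdot\nabla D_j=0$ and $\dv v=n-1$. If $j\notin I$, take $v:=y$. In both cases $\dv(\psi v)\ge\psi$, and $|v|\le Cr$ on $B(x_0,r)$. Outside the closure of this ball, $\psi$ vanishes on $T_j$ and on $\pa^*T_j$. Hence $\int_{T_j}D_j\le Cr\,\me(\mt)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
If $|I|\le3$, then \eqref{gbound} and \eqref{poinc} give $|\mg|\le Cr\,\me$. If $|I|\ge4$, then $\rho\le r$ on $B(x_0,r)$. We apply \eqref{hardy} with $\varphi=1$ near $\overline{B(x_0,r)}$, so that its last term vanishes. With \eqref{gbound} and \eqref{wpsi} this gives $|\mg|\le Cr^\gamma\me$.

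The constants do not depend on $r$. For small $r$, the right side of \eqref{identity} is therefore at least $\frac12\me$. We conclude by \eqref{poinc} and \eqref{L1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{films}]
That (i) implies (ii) is Taylor's theorem \cite{Taylor}. Assume (ii). Near a point of $\Sigma$, the closures of the complementary regions form a Plateau partition $\ms$ with $c_{ij}=1$ and $p_i=0$. Let $B$ be the ball given by Theorem \ref{small}, and let $\phi$ be as in (i).

On $B\setminus\phi(\Sigma\cap B)$ the Brouwer degrees $\deg(\phi,B\cap\operatorname{int}S_i,\cdot)$ are locally constant and add up to one. Near $\pa B$ they equal $\chi_{S_i}$. Assign each point to the first $i$ for which the degree is nonzero. This defines a partition $\mt$ that agrees with $\ms$ near $\pa B$, and whose boundaries in $B$ lie in $\phi(\Sigma\cap B)$. That set has finite area, so the $T_i$ have finite perimeter, and
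\[
\h^2(\Sigma\cap B)=E(\ms;B)\le E(\mt;B)\le\h^2(\phi(\Sigma\cap B)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
\step{Step 1: Removing the rigid motions.}
Choose Killing fields $Y_1,\dots,Y_m$ whose normal components form a basis for the normal components of all Killing fields. By linear independence there are $\varphi^1,\dots,\varphi^m\in C_c^\infty(M;\R^N)$ with
\[
\sum_{i<j}\int_{\Sigma_{ij}}(\varphi^a_i-\varphi^a_j)\,Y_b\cdot\nu_{ij}=\delta_{ab}.
\]
Consider the conditions
\begin{equation}\label{gauge}
\sum_i\int(\chi_{T_i}-\chi_{S_i})\varphi_i^a=0,\qquad a=1,\dots,m.
\end{equation}
If we move $\mt$ by $\exp(\sum s_bY_b)$, the left sides become a function of $s\in\R^m$. For $\mt=\ms$ this function vanishes at $0$ and has the identity as its differential there. For $\mt$ near $\ms$ in $L^1$ it is $C^1$-close to that function. So a small motion achieves \eqref{gauge}.

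By \eqref{L1}, it suffices to prove $E(\mt)-E(\ms)\ge C^{-1}\beta(\mt)$ for partitions near $\ms$ that have the right volumes and satisfy \eqref{gauge}. Suppose this fails. Then there is a sequence of such partitions, whose index we suppress, with
\begin{equation}\label{bad}
|\mt\Delta\ms|\to0,\qquad \e^2:=\beta(\mt)>0,\qquad \limsup\frac{E(\mt)-E(\ms)}{\e^2}\le0 .
\end{equation}
We pass to subsequences freely.

\step{Step 2: A global calibration and first bounds.}
Cover $M$ by finitely many balls from Proposition \ref{calib}. If $M=\R^n$, we also use the exterior of a large ball, where we take all $\xi_i=0$. Patch the fields by a smooth partition of unity.

The new fields satisfy (I) and (II), since the local fields $\xi_{ij}$ all agree on $\Sigma_{ij}$. Hence \eqref{identity} and \eqref{gbound} hold. The quantity $c_{ij}-\xi_{ij}\cdot\nu$ is a convex combination of its nonnegative local versions. So (III), and with it \eqref{hardy}, holds on each compact set where the corresponding cutoff is positive. In particular
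\begin{equation}\label{short}
|\xi_{ij}|\le c_{ij}-C^{-1}(d_i^2+d_j^2).
\end{equation}
Summing \eqref{hardy} over the cover and using \eqref{wpsi}, we get
\begin{equation}\label{garding}
\sum_j\int_{T_j}\rho^{-\gamma}w_j\le C(\me+\e^2).
\end{equation}
Splitting $M$ along $\{\rho=\sigma\}$ gives $|\mg|\le C\sigma^\gamma(\me+\e^2)+C_\sigma\e^2$. For small $\sigma$, \eqref{identity} and \eqref{bad} then yield
\[
\me\le C\e^2 .
\]
Applying \eqref{GG} to $\varphi\xi_i$, with $\varphi$ a test function, we also see that the weighted area measures of $\mt$ converge weakly to that of $\ms$.

Fix $\delta>0$. By \eqref{short} and the definition of $\e$, both the perimeter and the volume of $T_j$ in $\{d_j>\delta/2\}$ are at most $C_\delta\e^2$. The Sobolev inequality, applied to $\chi_{T_j}$ times a cutoff, improves the second bound:
\begin{equation}\label{far}
\h^{n-1}(\pa^*T_j\cap\{d_j>\delta\})\le C_\delta\e^2,\qquad |T_j\cap\{d_j>\delta\}|=o(\e^2).
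\end{equation}

Let $\Gamma_\delta$ be the $\delta$-neighborhood of $\Gamma$. We claim that
\begin{equation}\label{noconc}
\lim_{\delta\to0}\ \limsup\ \sum_j\Big(\frac1{\e^2}\int_{T_j\cap\Gamma_\delta}w_j+\frac1\e\,|(T_j\setminus S_j)\cap\Gamma_\delta|\Big)=0 .
\end{equation}
The volume here is at most $C\delta s+\e^2/s$ for $s\le\delta$, and we take $s=\e/\sqrt\delta$. In the first term, the set $\{\rho<\sigma\}$ contributes at most $C\sigma^\gamma$, by \eqref{garding}. Elsewhere $w_j\le C_\sigma d_j$, and by \eqref{far} we may discard the points where $d_j$ exceeds a small fixed multiple of $\sigma$.

For small $\delta$, each remaining point lies within $\delta$ of the junction of three cells whose index set $J$ contains $j$. Otherwise it would be close to four cells, and \eqref{rhoJ} would give $\rho<\sigma$. At such a point $d_j\le C\delta^{1-\gamma}\psi_{j,J}$. By \eqref{hardy}, these points contribute at most $C_\sigma\delta^{1-\gamma}$. The claim follows.

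\step{Step 3: The limit along a face.}
Let $\Sigma'\Subset\Sigma_{ij}\setminus\Gamma$ be a smooth relatively open subset. We work in a thin tube of points $z+t\nu_{ij}(z)$, with $z\in\Sigma'$ and $|t|<t_0$. Put
\[
u:=\chi_{T_i}-\chi_{S_i},\qquad\zeta:=\xi_{ij}/c_{ij},
\]
and let $\nu^T$ be the outer normal of $T_i$. On $T_{ij}$ the density of $e$ is
\begin{equation}\label{density}
\tfrac12c_{ij}\big(|\nu^T-\zeta|^2+1-|\zeta|^2\big).
\end{equation}
By \eqref{far}, the phases other than $i$ and $j$ have perimeter $O(\e^2)$ and volume $o(\e^2)$ in the tube. With \eqref{short} we conclude that, in the tube,
\begin{equation}\label{tilt}
\int_{\pa^*T_i}|\nu^T-\nabla t|^2+t^2\le C\e^2 .
\end{equation}

Define functions on $\Sigma'$ by
\[
h^\pm(z):=\int_{\pm t>0}|u|\,dt,\qquad G^\pm(z):=\int_{\pm t>0}|t||u|\,dt .
\]
Their total variations are bounded by $C\int_{\pa^*T_i}|\nu^T-\nabla t|$ and $C\int_{\pa^*T_i}|t||\nu^T-\nabla t|$ respectively. By \eqref{tilt}, \eqref{L1} and the Cauchy--Schwarz inequality, $h^\pm/\e$ and $G^\pm/\e^2$ are bounded in $BV(\Sigma')$. So we may assume that they converge in $L^1$ and almost everywhere.

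We now slice along the normal lines \cite[Theorem 3.108]{AFP}. The lines along which one enters $T_i$ as $t$ increases have measure $O(\e^2)$, by \eqref{tilt}. So do the lines that meet the boundary of a third phase. The lines with no jump have measure $O(\e)$. Every other line has a single jump, from $T_i$ to $T_j$, at $t=h^+-h^-$. On such a line $h^+h^-=0$ and $G^\pm=\frac12(h^\pm)^2$. Hence there is a function $f=f_{ij}$, with positive and negative parts $f_\pm$, such that
\begin{equation}\label{conv}
h^\pm/\e\to f_\pm,\qquad G^\pm/\e^2\to\tfrac12f_\pm^2\qquad\text{in }L^1(\Sigma').
\end{equation}

Exhaust each face by such sets $\Sigma'$. By \eqref{far} and \eqref{noconc}, nothing is lost in the limit away from the tubes. So for bounded continuous functions $\varphi_i$,
\begin{equation}\label{linear}
\frac1\e\sum_i\int(\chi_{T_i}-\chi_{S_i})\varphi_i\to\sum_{i<j}\int_{\Sigma_{ij}}(\varphi_i-\varphi_j)f_{ij}.
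\end{equation}
In the same way, $\beta(\mt)=\e^2$ and \eqref{garding} give
\begin{equation}\label{norm}
\sum_{i<j}\int_{\Sigma_{ij}}f_{ij}^2=2,\qquad \sum_{i<j}\int_{\Sigma_{ij}}\rho^{\alpha-2}f_{ij}^2<\infty .
\end{equation}

The field $\zeta$ is $C^2$ up to each side of the face. By (II), the one-sided derivatives $X^\pm:=\pa_t\zeta|_{t=0^\pm}$ are tangential. Also
\[
1-|\zeta|^2=\mu^\pm t^2+o(t^2),\qquad\mu^\pm:=-|X^\pm|^2-\nu_{ij}\cdot\pa_t^2\zeta|_{t=0^\pm}\ge0.
\]
Below, $X$, $\mu$ and $\pa_t\dv\zeta$ are taken from the side $t>0$ where $f>0$, and from the side $t<0$ elsewhere.

The contribution of the tube to $-\mg$ is $\int ug_{ij}+o(\e^2)$, and $g_{ij}$ vanishes at $t=0$. Thus \eqref{conv}, \eqref{far}, \eqref{noconc} and \eqref{gbound} give
\begin{equation}\label{limG}
-\frac{\mg}{\e^2}\to\sum_{i<j}\frac{c_{ij}}2\int_{\Sigma_{ij}}f^2\,\pa_t\dv\zeta .
\end{equation}

We turn to the two terms of \eqref{density}. The area formula over the lines with a single jump, together with Fatou's lemma, gives
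\[
\liminf\e^{-2}\int_{T_{ij}}(1-|\zeta|^2)\ge\int_{\Sigma'}\mu f^2,
\]
where the integral on the left is taken in the tube.

For the other term, let $V$ be a smooth tangential field with compact support in $\Sigma'$. Extend it to be constant along normal lines, and cut it off near $|t|=t_0$. We use the inequality
\[
\tfrac12\e^{-2}|\nu^T-\zeta|^2\ge\e^{-1}V\cdot(\zeta-\nu^T)-\tfrac12|V|^2 .
\]
The function $V\cdot\zeta$ is Lipschitz and vanishes at $t=0$. So the Gauss--Green theorem and \eqref{tilt} give
\begin{align*}
\frac1\e\int_{T_{ij}}V\cdot\nu^T&=\frac1\e\int u\dv V+O(\e)\to\int_{\Sigma'}f\dv_\Sigma V,\\
\frac1\e\int_{T_{ij}}V\cdot\zeta&=\frac1\e\int u\dv\big((V\cdot\zeta)\nabla t\big)+O(\e)\to\int_{\Sigma'}f\,V\cdot X .
\end{align*}
Moreover $\int_{T_{ij}}|V|^2\to\int_{\Sigma'}|V|^2$, by the convergence of the area measures. Taking the supremum over $V$ and exhausting the faces, we find that $f\in H^1_{\rm loc}$ and
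\begin{equation}\label{limE}
\liminf\frac{\me}{\e^2}\ge\sum_{i<j}\frac{c_{ij}}2\int_{\Sigma_{ij}}|\nabla f+fX|^2+\mu f^2 .
\end{equation}
Since $|X|\le C\rho^{\alpha-1}$, it follows from \eqref{norm} that $f_{ij}\in H^1(\Sigma_{ij})$.

\step{Step 4: The condition at the junctions.}
Work near a point of $\Gamma\setminus Z$, say between the phases $1,2,3$, using the smooth functions $\ell_1,\ell_2,\ell_3$ of a chart from the cover. On $\Sigma_a$ we have $\nabla\ell_a=\lambda_ac_a\nu_a$ with $\lambda_a>0$. On $\Gamma$ the three $\lambda_a$ have a common value $\lambda$, because both $\sum_a\nabla\ell_a$ and $\sum_ac_a\nu_a$ vanish there.

Let $\Omega$ be a smooth field of skew-symmetric matrices, bounded independently of $\delta$ and supported in $\Gamma_\delta$ near the point. Apply \eqref{GG} to $\mt$ and to $\ms$, with the fields $\Omega\nabla\ell_i$ for $i\le3$ and zero for the other phases. The interfaces of $\ms$ contribute nothing. On $T_a$ the integrand is at most $C|\nu^T_a-m_a|$, and the other interfaces have area $O(\e^2)$. By (III), the Cauchy--Schwarz inequality and the convergence of the area measures,
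\[
\limsup\frac1\e\Big|\sum_{i\le3}\int(\chi_{T_i}-\chi_{S_i})\dv(\Omega\nabla\ell_i)\Big|\le C\sqrt\delta .
\]
By skew-symmetry, $\dv(\Omega\nabla\ell_a)=\lambda_ac_a\dv_\Sigma(\Omega\nu_a)$ on $\Sigma_a$. So \eqref{linear} gives
\[
\Big|\sum_a\int_{\Sigma_a}\lambda_ac_af_a\dv_\Sigma(\Omega\nu_a)\Big|\le C\sqrt\delta .
\]
Choose $\Omega=\varphi\mathsf J$ on $\Gamma$, where $\varphi$ is a fixed test function and $\mathsf J$ is extended by zero on the tangent space of $\Gamma$. Integrating by parts on each face and letting $\delta\to0$, we obtain $\int_\Gamma\varphi\lambda\sum_ac_af_a=0$. Hence $f\in\mathbf H$.

\step{Step 5: Conclusion.}
Write $\zeta=\zeta^t\nabla t+\zeta^\top$, and let $H_t$ be the mean curvature of the level set $\Sigma_t$ of $t$. Then
\[
\dv\zeta=\pa_t\zeta^t+H_t\zeta^t+\dv_{\Sigma_t}\zeta^\top .
\]
Differentiating at $t=0^\pm$ gives
\[
\pa_t\dv\zeta=-\mu-|X|^2-|\II|^2+\dv_\Sigma X .
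\]
The sum of the integrands in \eqref{limG} and \eqref{limE} is therefore
\[
|\nabla f|^2-|\II|^2f^2+\dv_\Sigma\big(f_+^2X^++f_-^2X^-\big).
\]
By (I) and \eqref{norm}, the field in parentheses is in $W^{1,1}$, and we may apply the divergence theorem.

It remains to compute $X^\pm_a\cdot\eta_a$ on $\Gamma\setminus Z$. Fix one of the three cells, and take derivatives from within it. For $V\in\Pi$, (II) shows that the projection of $\pa_V\xi_a$ onto $\Pi$ is a multiple of $\mathsf J\xi_a$. The three multiples agree, since $\sum_a\xi_a=0$. Their common value is a linear form in $V$.

Take $V=\eta_a$ for each of the two faces bounding the cell. Since $\xi_a=c_a\nu_a$ along these faces, the form agrees with the form $\vartheta$ of \eqref{theta} on two independent vectors, and hence everywhere. Taking $V=\nu_a$ now gives $X_a^\pm\cdot\eta_a=\vartheta(\nu_a)=q_a$.

From \eqref{identity}, \eqref{bad}, \eqref{limG} and \eqref{limE} we conclude that $Q(f)\le0$. By \eqref{linear}, $f$ satisfies the linearized volume constraints. Strict stability then forces $f$ to be the normal component of a Killing field. Finally \eqref{gauge} and \eqref{linear} give $f=0$, contradicting \eqref{norm}.
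\end{proof}

\section{Construction of a Suitable Calibration.}\label{construct}

In this section we prove Proposition \ref{calib}. We take $x_0=0$ and shrink the neighborhood of $0$ as needed. If $|I|=1$ we may take all $\xi_i=0$, so assume $|I|\ge2$.

\step{A first approximation.}
Let $\Phi$ be the chart from (P1), and put $\ell_i^0:=A_i\cdot\Phi$ for $i\in I$. On $\Sigma_{ij}$ we have $\nabla\ell^0_{ij}=\lambda_{ij}c_{ij}\nu_{ij}$, with $\lambda_{ij}>0$ of class $C^{\alpha}$. Where three cells meet, (P2) forces the three factors $\lambda_{ij}$ to agree. So they define one function $\lambda$ on $\Sigma$. It is of class $C^\alpha$, because by \eqref{rhoJ} points $x,x'$ on two faces lie within $C|x-x'|$ of a point common to both faces.

Extend $\lambda$ to a positive $C^\alpha$ function, and put $\xi_i^0:=\nabla\ell^0_i/\lambda$. These fields are of class $C^\alpha$, and
\[
\xi^0_{ij}=c_{ij}\nu_{ij}\quad\text{on }\Sigma_{ij}.
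\]
In particular, the points $\xi_i^0(0)$ form a simplex congruent to $(A_i)$. We rename them $A_i$ and replace $\Phi$ by $D\Phi(0)^{-1}\Phi$. We may thus assume $D\Phi(0)=\mathrm{Id}$ and $\lambda(0)=1$.

\step{Construction on one ball.}
Fix a large number $\Lambda$, depending only on the weights, to allow for the passages to smaller balls below. Call a ball $B=B(x_B,r)$ \emph{admissible} if the set $J$ of indices of the cells containing $x_B$ has at most three elements, and $B(x_B,\Lambda r)$ meets no other cell. Let $L_i$ be the first-order Taylor polynomial of $\ell_i^0$ at $x_B$.

\begin{Lemma}\label{oneball}
Let $B$ be a small admissible ball near $0$. For $i\in I$ there are smooth functions $\ell_i^B$ and Lipschitz fields $\xi_i^B$ on $B$, the latter smooth on each $S_k\cap B$, with the following properties.
\begin{enumerate}[(a)]
\item For $i,j\in J$, one has $|\xi^B_{ij}|=c_{ij}$ on $B$. On $\Sigma_{ij}\cap B$ one has $\ell^B_{ij}=0$ and $\xi^B_{ij}=c_{ij}\nu_{ij}$.
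\item For $m=0,1,2$,
\[
|\nabla^m(\ell_i^B-L_i)|\le Cr^{1+\alpha-m},\qquad|\nabla^m(\xi_i^B-\xi_i^0(x_B))|\le Cr^{\alpha-m}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
For $i\notin J$, and for all $i$ if $|J|=1$, take $\ell_i^B=L_i$ and $\xi_i^B=\xi_i^0(x_B)$. Rescale $B$ to unit size. The hypersurfaces $\{\ell^0_{ij}=0\}$, $i,j\in J$, are then $Cr^\alpha$-close in $C^{1,\alpha}$ to their tangent planes at $x_B$, and the faces have mean curvature $O(r)$.

If $J=\{1,2\}$, interior estimates for graphs of constant mean curvature show that the face is $C_mr^\alpha$-close to its tangent plane in every $C^m$. Let $\ell^B_{12}$ be $\lambda(x_B)c_{12}$ times the signed distance to the face, and let $\xi^B_{12}$ be $c_{12}$ times the gradient of that distance. Take $\ell_1^B=L_1$ and $\xi_1^B=\xi_1^0(x_B)$.

Now let $J=\{1,2,3\}$, and let $a$ run over $12,23,31$. We first estimate the faces up to the junction. Their smoothness goes back to \cite{KNS}, and curvature bounds of this kind appear in \cite{MN}.

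In suitable coordinates $(y,z)\in\R^{n-2}\times\R^2$, the sheets of the tangent cone at $x_B$ are $\{(y,te_a):t\ge0\}$. Their unit normals $n_a$ satisfy $\sum c_an_a=\sum c_ae_a=0$. Hence $(U,s)\mapsto(U\cdot n_a+s)_a$ is an isomorphism of $\R^2\times\R$ onto $\R^3$. By the implicit function theorem there is a unique small map $W=(U,s)$ of $(y,t)$ for which each point
\[
F_a(y,t):=(y,\ te_a+U+sn_a)
\]
lies on $\{\ell^0_a=0\}$, and $\|W\|_{C^{1,\alpha}}\le Cr^\alpha$. By uniqueness, $s=0$ at $t=0$, and $F_a(y,0)$ is the junction point over $y$. Thus $F_a$ parametrizes $\Sigma_a$ for $t\ge0$.

The area element of $F_a$ is $1+\pa_tU\cdot e_a+\frac12|\nabla(U\cdot n_a+s)|^2+O(|\nabla W|^3)$. The weighted sum of the three area elements is therefore a smooth function
\[
\mathcal A(\nabla W)=\sum_ac_a\Big(1+\tfrac12|\nabla(U\cdot n_a+s)|^2\Big)+O(|\nabla W|^3),
\]
which is uniformly convex near $0$. By (P2) there is a smooth function $b$, bounded with its derivatives independently of $B$, such that
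\[
\int_{t>0}D\mathcal A(\nabla W):\nabla\varphi=r\int_{t>0}b(\nabla W)\cdot\varphi
\]
for all test functions $\varphi$ whose $s$-component vanishes at $t=0$.

This is a strongly elliptic system, with a Dirichlet condition for $s$ and natural conditions for $U$. We apply the Schauder estimates \cite{ADN} to tangential difference quotients, recover $\pa_t^2W$ from the equation, and iterate. It follows that $W$ is smooth up to $t=0$, with $\|W\|_{C^m}\le C_mr^\alpha$ on a smaller half-ball.

Extend the faces smoothly past the junction, keeping these bounds. Let $\delta_a$ be $\lambda(x_B)c_a$ times the signed distance to the extension of $\Sigma_a$. On $\Sigma_{31}$, the functions $\delta_{12}$ and $\delta_{23}$ both vanish to exactly first order at the junction. So $k:=-\delta_{12}/\delta_{23}$ is smooth on $\Sigma_{31}$, and $k=1+O(r^\alpha)$ in every $C^m$. Extend $k$ to the ball with the same bounds, and put
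\[
\ell_2^B:=L_2,\qquad\ell_1^B:=L_2-\delta_{12},\qquad\ell_3^B:=L_2+k\delta_{23}.
\]
These functions have the required properties. The functions $\ell^B_{12}$ and $\ell^B_{23}$, together with $y$, are smooth coordinates in which the three faces are flat.

The vectors $\nabla\ell_a^B(x)$ are the sides of a triangle in a plane $\Pi(x)$. For each $a$, place in $\Pi(x)$ a triangle $\Delta_a(x)$ with side lengths $c_{12},c_{23},c_{31}$ and the same orientation, whose side $a$ points along $\nabla\ell^B_a(x)$. Then $\Delta_a$ is obtained from $\Delta_{12}$ by a rotation of $\Pi(x)$ through a smooth angle $\theta_a(x)$, which is $O(r^\alpha)$ in every $C^m$. By (P2), $\theta_a=0$ on the junction.

Consider the cell bounded by the faces $a$ and $a'$. In the flat coordinates, let $\pi_a$ be the projection onto $\Sigma_a$ along the other face, keeping $y$ fixed, and define $\pi_{a'}$ likewise. On this cell put
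\[
\theta:=\theta_a\circ\pi_a+\theta_{a'}\circ\pi_{a'}.
\]
Then $\theta=\theta_a$ on $\Sigma_a$, since $\pi_{a'}$ maps $\Sigma_a$ to the junction. So $\theta$ is continuous, and it is smooth on each closed cell. Let the vectors $\xi^B_a$ be the sides of $\Delta_{12}$ rotated through $\theta$, and let $\xi_1^B:=\xi_1^0(x_B)$. On $\Sigma_a$ this triangle is $\Delta_a$, which gives (a). Scaling back gives (b).
\end{proof}

\step{Patching the balls together.}
If $|I|\le3$, one admissible ball about $0$ suffices. Suppose $|I|\ge4$. For $x\notin Z$, list the numbers $D_l(\Phi(x))$ in increasing order as $0=D_{(1)}\le D_{(2)}\le\cdots$, so that $D_{(4)}\approx\rho(x)$.

Fix a small $\kappa>0$, and let $m\le3$ be the largest index with $D_{(m)}\le\kappa^{8-2m}D_{(4)}$. By \eqref{rhoJ}, $x$ is within $C\kappa^{8-2m}\rho(x)$ of a point $x_B$ common to the corresponding $m$ cells. The other cells are at distance at least $C^{-1}\kappa^{6-2m}\rho(x)$ from $x$. So the ball of radius $\kappa^{7-2m}\rho(x)$ about $x_B$ is admissible and contains $x$ in its inner half.

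We can therefore choose a Whitney partition of unity $\{\chi_B\}$ on the complement of $Z$, with bounded overlap and $|\nabla^m\chi_B|\le C\rho^{-m}$, in which each $\chi_B$ is supported in an admissible ball $B$ of radius $\approx\rho$. Put
\[
\tilde\ell_i:=\sum_B\chi_B\ell_i^B,\qquad\tilde\xi_i:=\sum_B\chi_B\xi_i^B,
\]
and extend these by $\ell_i^0$ and $\xi_i^0$ on $Z$. By Lemma \ref{oneball}(b),
\[
|\nabla^m(\tilde\ell_i-\ell_i^0)|\le C\rho^{1+\alpha-m}\ \ (m=0,1),\qquad|\nabla^2\tilde\ell_i|\le C\rho^{\alpha-1},\qquad|\tilde\xi_i-\xi_i^0|\le C\rho^\alpha,
\]
and $\tilde\xi_i$ satisfies (I). Hence $\nabla\tilde\ell_i$ and $\tilde\xi_i$ are of class $C^\alpha$, and both are close to $A_i$ near $0$. By Lemma \ref{oneball}(a), $\tilde\xi_i$ satisfies (II), and $\tilde\ell_{ij}=0$ on $\Sigma_{ij}$.

Start from a point of $S_k$ and move with velocity $a_j$ in the chart $\Phi$. Then $\tilde\ell_{kj}$ increases strictly, and it vanishes when $\Sigma_{kj}$ is reached. So $S_k=\{\tilde\ell_k=\max_l\tilde\ell_l\}$. Let $\pi$ be the orthogonal projection onto the orthogonal complement of the $A_i$. Then
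\[
\Psi(x):=\sum_{i\in I}\tilde\ell_i(x)\,a_i+\pi x
\]
is the required chart, and $\ell_{ij}=\tilde\ell_{ij}$.

Fix $i,j\in I$, and let $d:=D_i+D_j\approx\dist(\cdot,\Sigma_{ij})$. We have $d^2(d+\rho)^{\alpha-2}\le C(\omega_i+\omega_j)$. We claim that
\begin{equation}\label{almost}
|\tilde\xi_{ij}|^2\le c_{ij}^2+C(\omega_i+\omega_j),\qquad|\tilde\xi_{ij}-c_{ij}m_{ij}|^2\le C(\omega_i+\omega_j).
\end{equation}
Suppose first that $d$ is a small fraction of $\rho$. Then every ball $B$ containing the point has $i,j\in J$, so $|\tilde\xi_{ij}|\le c_{ij}$ by convexity. The difference $\tilde\xi_{ij}-c_{ij}m_{ij}$ vanishes on $\Sigma_{ij}$, so it is at most $Cd\rho^{\alpha-1}$. In the remaining case $d^\alpha\le C(\omega_i+\omega_j)$, and both bounds follow from H\"older continuity.

\step{Shortening the edges.}
For $j\in I$ and a large constant $\Theta$, put
\[
\xi_j:=\tilde\xi_j-\Theta\,\omega_j\,a_j .
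\]
The function $\omega_j$ is continuous, is smooth on each $S_k\setminus Z$, and satisfies the bounds in (I). It vanishes with its gradient on $S_j\setminus Z$. So (I) and (II) persist.

Near $0$, \eqref{dual} gives $a_j\cdot\tilde\xi_{ij}\ge\frac12$ and $a_i\cdot\tilde\xi_{ij}\le-\frac12$. With \eqref{almost},
\[
|\xi_{ij}|^2\le c_{ij}^2+\big(C-\Theta+C\Theta^2(\omega_i+\omega_j)\big)(\omega_i+\omega_j).
\]
We first choose $\Theta$ large and then $B_0$ small, so that $|\xi_{ij}|^2\le c_{ij}^2-\omega_i-\omega_j$. For $i,j\in I$, property (III) now follows from \eqref{almost} and the identity
\[
2c_{ij}(c_{ij}-\xi_{ij}\cdot\nu)=|c_{ij}\nu-\xi_{ij}|^2+c_{ij}^2-|\xi_{ij}|^2 .
\]

It remains to treat the absent phases. For $l\notin I$, project $P_l$ orthogonally onto the affine hull of $(P_i)_{i\in I}$. Let $\xi_l$ be the constant field equal to the image of this projection under the congruence $P_i\mapsto A_i$. By the affine independence in \eqref{weights}, the projection strictly shortens every edge having an endpoint outside $I$. Since $\xi_i(0)=A_i$ for $i\in I$, we get $|\xi_{lj}|\le c_{lj}-C^{-1}$ near $0$ for all $j\ne l$. This is the remaining case of (III), and Proposition \ref{calib} is proved. \qed

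\begin{thebibliography}{FHLS2}

\bibitem[AFM]{AFM} E. Acerbi, N. Fusco and M. Morini, \emph{Minimality via second variation for a nonlocal isoperimetric problem}, Comm. Math. Phys. 322 (2013).

\bibitem[AS]{AS} A. Adimurthi and P. Sternberg, \emph{Local minimizers in 3d of vector Allen--Cahn with a quadruple junction}, arXiv:2502.17687.

\bibitem[ADN]{ADN} S. Agmon, A. Douglis and L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. 17 (1964).

\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem[Br]{Brakke} K. Brakke, \emph{Minimal cones on hypercubes}, J. Geom. Anal. 1 (1991).

\bibitem[CLM]{CLM} M. Cicalese, G. P. Leonardi and F. Maggi, \emph{Improved convergence theorems for bubble clusters I. The planar case}, Indiana Univ. Math. J. 65 (2016).

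\bibitem[CES]{CES} M. Colombo, N. Edelen and L. Spolaor, \emph{The singular set of minimal surfaces near polyhedral cones}, J. Differential Geom. 120 (2022).

\bibitem[DPM]{DPM} G. De Philippis and F. Maggi, \emph{Sharp stability inequalities for the Plateau problem}, J. Differential Geom. 96 (2014).

\bibitem[FHLS1]{FHLS1} J. Fischer, S. Hensel, T. Laux and T. Simon, \emph{The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions}, arXiv:2003.05478.

\bibitem[FHLS2]{FHLS2} J. Fischer, S. Hensel, T. Laux and T. Simon, \emph{Local minimizers of the interface length functional based on a concept of local paired calibrations}, arXiv:2212.11840.

\bibitem[HL]{HL} S. Hensel and T. Laux, \emph{Weak-strong uniqueness for the mean curvature flow of double bubbles}, Interfaces Free Bound. 25 (2023).

\bibitem[HMRR]{HMRR} M. Hutchings, F. Morgan, M. Ritor\'e and A. Ros, \emph{Proof of the double bubble conjecture}, Ann. of Math. 155 (2002).

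\bibitem[KNS]{KNS} D. Kinderlehrer, L. Nirenberg and J. Spruck, \emph{Regularity in elliptic free boundary problems I}, J. Analyse Math. 34 (1978).

\bibitem[LM1]{LM1} G. Lawlor and F. Morgan, \emph{Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms}, Pacific J. Math. 166 (1994).

\bibitem[LM2]{LM2} G. Lawlor and F. Morgan, \emph{Curvy slicing proves that triple junctions locally minimize area}, J. Differential Geom. 44 (1996).

\bibitem[LeM]{LeM} G. P. Leonardi and F. Maggi, \emph{Improved convergence theorems for bubble clusters II. The three-dimensional case}, Indiana Univ. Math. J. 66 (2017).

\bibitem[Ma]{Maggi} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem[MN]{MN} E. Milman and J. Neeman, \emph{The Gaussian double-bubble and multi-bubble conjectures}, Ann. of Math. 195 (2022).

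\bibitem[MX]{MX} E. Milman and B. Xu, \emph{Standard bubbles (and other M\"obius-flat partitions) on model spaces are stable}, arXiv:2504.11185.

\bibitem[Mo]{Morgan} F. Morgan, \emph{Strict calibrations, constant mean curvature, and triple junctions}, as cited in \cite[\S1.1]{MX}.

\bibitem[MR]{MR} F. Morgan and A. Ros, \emph{Stable constant-mean-curvature hypersurfaces are area minimizing in small $L^1$ neighborhoods}, Interfaces Free Bound. 12 (2010).

\bibitem[Su]{Sullivan} \emph{Sullivan's multi-bubble isoperimetric conjecture and its spherical analogue}, preprint, arXiv:2612.10723.

\bibitem[Ta]{Taylor} J. E. Taylor, \emph{The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces}, Ann. of Math. 103 (1976).

\bibitem[Wa]{Wang} Z. Wang, \emph{Noncritical multi-bubbles and hyperbolic double bubbles}, arXiv:2611.00252.

\bibitem[Wh]{White} B. White, \emph{A strong minimax property of nondegenerate minimal submanifolds}, J. Reine Angew. Math. 457 (1994).

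\end{thebibliography}

\end{document}
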